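# Galois parameters for $p$-adic representations of $\mathrm{GL}_2(F)$, and the $p$-adic Jacquet–Langlands correspondence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be any finite extension of $\mathbf Q_p$. We attach two-dimensional semisimple representations of $\mathrm{Gal}_F$ to absolutely irreducible admissible representations of $\mathrm{GL}_2(F)$ of Gelfand–Kirillov dimension at most $[F:\mathbf Q_p]$. We treat supersingular mod $p$ representations for odd $p$, and non-ordinary unitary Banach representations for all $p$. The construction is purely local: we show that the Galois action on Scholze's functor satisfies a Cayley–Hamilton identity of degree two. When the parameter is irreducible, we deduce that the associated representation of the quaternion group has scalar endomorphisms and determines the original representation.

The main new tool is a vanishing theorem on a space of two successive modifications of vector bundles on the Fargues–Fontaine curve. It makes excursion operators available with $p$-adic coefficients.

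## 1. Introduction

### 1.1. Prologue

Let $F/\mathbf Q_p$ have degree $d$, and put $G=\mathrm{GL}_2(F)$. For $F=\mathbf Q_p$, Colmez's functor [Col10] takes $p$-adic representations of $G$ to Galois representations. A central theorem of Paškūnas [Paš13], completed in [CDP14], says that absolutely irreducible non-ordinary Banach representations are sent to two-dimensional ones.

For other fields $F$, no comparable theorem has been available. Supersingular representations are numerous and unclassified [BP12]. Breuil's generalization of Colmez's functor produces representations of $\mathrm{Gal}_{\mathbf Q_p}$, which in the global examples of [BHHMS25] are tensor inductions. Scholze's functor [Sch18] does produce representations of $\mathrm{Gal}_F$, but they are typically infinite-dimensional. The existing proofs that they are built from a two-dimensional representation pass through the cohomology of Shimura curves.

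This paper proves such a statement for every $F$ by a local argument, starting from the work of Hansen–Mann [HM22] on Scholze's functor.

### 1.2. Context and the main theorems

Let $D/F$ be the quaternion division algebra and $C=\widehat{\overline F}$. Fix a finite extension $L/\mathbf Q_p$, with ring of integers $\mathfrak o$, uniformizer $\varpi$ and residue field $k$. To an admissible smooth representation $\pi$ of $G$, Scholze attaches
$$\mathcal J^i(\pi)=H^i(\mathbf P^1_C,\mathcal F_\pi),\qquad 0\le i\le 2.$$
These are admissible representations of $D^\times$ with a commuting continuous action of $\mathrm{Gal}_F$. For an admissible unitary Banach representation $\Pi$ with unit ball $\Theta$, one puts $\mathcal J^i(\Pi)=(\varprojlim_n\mathcal J^i(\Theta/\varpi^n))[1/p]$, as in [Paš22].

We write $\dim_G$ for Gelfand–Kirillov dimension, with $\dim_G\Pi=\dim_G\Theta/\varpi$. Let $\varepsilon$ be the cyclotomic character. Characters of $F^\times$ are viewed as Galois characters by class field theory, normalized as in §2.2.

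**Theorem 1.1.** *Let $p$ be odd. Let $\pi$ be an absolutely irreducible admissible supersingular $k$-representation of $G$, with central character $\zeta$ and $\dim_G\pi\le d$. Then $\mathcal J^1(\pi)\neq0$, and there is a unique continuous semisimple representation $\rho=\rho(\pi):\mathrm{Gal}_F\to\mathrm{GL}_2(\overline k)$ with determinant $\zeta\varepsilon^{-1}$ such that*
$$\gamma^2-\operatorname{tr}\rho(\gamma)\,\gamma+\det\rho(\gamma)=0\quad\text{on }\mathcal J^1(\pi),\text{ for all }\gamma\in\mathrm{Gal}_F.\tag{1.1}$$

Call a Banach representation *ordinary* if, after a finite extension of $L$, it is a subquotient of the parabolic induction of a unitary character.

**Theorem 1.2.** *Let $p$ be any prime. Let $\Pi$ be an absolutely irreducible admissible unitary $L$-Banach representation of $G$ which is not ordinary, with central character $\zeta$ and $\dim_G\Pi\le d$. Then $\mathcal J^1(\Pi)\ne0$, and there is a unique continuous semisimple $\rho(\Pi):\mathrm{Gal}_F\to\mathrm{GL}_2(\overline L)$ with determinant $\zeta\varepsilon^{-1}$ for which (1.1) holds on $\mathcal J^1(\Pi)$.*

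The dimension bound is the one expected of all representations in the $p$-adic Langlands correspondence. It is known for generic mod $p$ Hecke eigenspaces when $F$ is unramified [BHHMS23]. For odd $p$, Sorgdrager [Sor26] proved it for every admissible Banach representation with an infinitesimal character. Thus, for odd $p$, *every absolutely irreducible non-ordinary admissible unitary Banach representation of $\mathrm{GL}_2(F)$ with an infinitesimal character has a two-dimensional Galois parameter.*

For $F=\mathbf Q_p$ and generic supersingular $\pi$, the global computation of Hu–Wang [HW22] shows that $\rho(\pi)$ is the usual parameter up to a Tate twist. We do not prove that $\pi\mapsto\rho(\pi)$ is injective or surjective, and we say nothing about $\mathrm{GL}_n$ for $n>2$.

Here is a sketch of the proof. With $\ell$-adic coefficients, V. Lafforgue [Laf18] and Fargues–Scholze [FS21] obtain $\operatorname{tr}\rho(\gamma)$ by creating two legs, moving one of them along $\gamma$, and annihilating them. Moving a leg requires Hecke operators to be locally constant in it. Their proof of this is unavailable for $\ell=p$, where the cohomology of a non-proper space depends on the base field. We prove local constancy for just one group, which turns out to be enough.

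Let $Y$ be the stack of chains
$$\mathcal E_0\subset\mathcal E_1\subset\mathcal E_2$$
of rank two bundles on the curve, modified first at $x$ and then at $y$, with $\mathcal E_0$ and $\mathcal E_2$ semistable of slopes $0$ and $1$. The two ends give sheaves $\mathcal F_0,\mathcal F_2$ attached to $\pi$. The group in question is $\mathrm{Ext}^2_Y(\mathcal F_0,\mathcal F_2)$.

On the open substack where $\mathcal E_1$ is stable, the comparison theorem of [HM22] and Poincaré duality identify the corresponding group with $\mathrm{End}_{D^\times}(\mathcal J^1(\pi))$. The complement has codimension one, so local cohomology along it begins a priori in degree $2$. We need it to begin in degree $4$, and we gain the two degrees separately:

1. The first comes from the vanishing of the Jacquet module of $\pi$.
2. The second comes from Nakayama's lemma. The local cohomology is a complete Iwasawa module, and it is also a module over the locally constant functions on $\mathbf P^1(F)$. We show that the dual of $\pi$ has no nonzero map to such a module. This is where the dimension bound enters.

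Finally, interchanging the order of the two modifications is an Atiyah flop. The Picard–Lefschetz formula for this flop becomes (1.1).

### 1.3. Applications to representation theory

Suppose that $\rho(\pi)$ is absolutely irreducible, and enlarge the coefficient field so that it is defined there. By [BLR91], the identity (1.1) forces a decomposition
$$\mathcal J^1(\pi)\cong\rho(\pi)\otimes\mathrm{JL}(\pi),$$
where $\mathrm{JL}(\pi)$ is a nonzero admissible representation of $D^\times$.

**Theorem 1.3.** *Let $\pi,\pi'$ be both as in Theorem 1.1 or both as in Theorem 1.2, with $\rho(\pi')$ absolutely irreducible. Then*
$$\mathrm{Hom}_{D^\times}(\mathcal J^1(\pi),\mathcal J^1(\pi'))=0\quad\text{unless }\pi\cong\pi',$$
*and $\mathrm{End}_{D^\times}(\mathrm{JL}(\pi'))$ consists of scalars. In particular, among such representations, the $D^\times$-representation $\mathrm{JL}(\pi')$ alone determines both $\pi'$ and $\rho(\pi')$.*

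For $F=\mathbf Q_p$ and generic mod $p$ representations, the assertion on endomorphisms is part of a theorem of Tang [Tan26].

The parameters also behave as expected under reduction and extensions.

**Theorem 1.4.** *Let $p$ be odd.*

1. *If $\Pi$ is as in Theorem 1.2, every absolutely irreducible supersingular subquotient of its reduction has parameter $\overline{\rho(\Pi)}^{\,\mathrm{ss}}$.*
2. *If $\pi,\pi'$ are as in Theorem 1.1 and $\rho(\pi)\not\cong\rho(\pi')$, every extension of $\pi$ by $\pi'$ with a central character splits.*

### 1.4. A word on notation

Let $B=TN$ be the upper triangular Borel subgroup, $\Sigma=B\backslash G=\mathbf P^1(F)$, and $W$ the Weil group of $F$.

To treat both kinds of coefficients together, let $A$ be $k$ or $\mathfrak o$, with fraction field $A'$. An *$A$-representation* is a flat, $\varpi$-adically complete $A$-module with an action that is smooth modulo each $\varpi^n$. It is *admissible* if $\overline\pi=\pi\otimes_Ak$ is. We put $\mathcal J^1(\pi)=\varprojlim\mathcal J^1(\pi/\varpi^n)$. An *isogeny* is a map which is invertible up to a nonzero element of $A$.

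All v-stacks are over $\overline{\mathbf F}_p$. A *complex* is a derived $\varpi$-complete complex of v-sheaves of $A$-modules whose reduction to $k$ is bounded, étale and overconvergent. Functors are derived and tensor products are completed. The $R\mathrm{Hom}$ between two complexes is derived $\varpi$-complete and commutes with reduction to $k$. So isomorphisms can be checked over $k$. If the reduction lies in degrees $\ge b$, then so does the $R\mathrm{Hom}$, and its $H^b$ is $A$-flat.

## 2. Geometric preparations

### 2.1. Recollections on the solid six functors

For a small v-stack $U$ with a pseudouniformizer $t\mid p$, let $\mathcal D^\varphi(U)$ be Mann's category of solid almost $\varphi$-modules over $\mathcal O^+/t$, with unit $\mathbf 1$. We use four results.

- **(M1)** The functor $\mathcal F\mapsto\mathcal F^+=\mathcal F\otimes\mathcal O^{+a}/t$ embeds overconvergent étale $\mathbf F_p$-complexes fully faithfully in $\mathcal D^\varphi(U)$, compatibly with pullback and tensor product [Man22, Theorem 3.9.23].
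- **(M2)** These categories carry a six functor formalism. For a smooth map $h$ of pure dimension $n$ between analytic adic spaces over $\mathbf Q_p$, there is a natural isomorphism $h^!=h^*(n)[2n]$ [Man22, Theorem 3.6.12, Proposition 3.9.13, §3.10].
- **(M3)** Let $S$ be strictly totally disconnected and $K$ a compact torsion-free $p$-adic Lie group. Every $M\in\mathcal D^\varphi(S\times BK)$ is the colimit of the objects $R\Gamma(K',M)$, for $K'\subset K$ open normal [Man22, Lemmas 3.4.19 and 3.4.26].
- **(M4)** Let $g:[\mathbf P^1_C/D^\times]\to\mathrm{Spd}\,C\times BD^\times$ be the projection and $\pi$ an admissible mod $p$ representation. Then $\mathcal J(\pi)^+\cong g_*(\mathcal F_\pi^+)$, where $\mathcal J(\pi)$ is the derived Scholze functor [HM22, Theorem 4.2].

By descent, (M2) applies to open substacks of projective line bundles over a characteristic zero untilt of a v-stack. Since $\mathcal D^\varphi$ depends only on the tilt, we may compose such maps taken for different untilts.

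The functor $(-)^+$ commutes with pushforward along closed immersions and along projections $\Sigma\times U\to U$. Indeed, over a strictly totally disconnected base, these maps are pulled back from maps of profinite sets.

Finally, $R\mathrm{Hom}_k$ is functorially a direct summand of $R\mathrm{Hom}_{\mathbf F_p}$, and $R\mathrm{Hom}_k(\mathcal F,k)=R\mathrm{Hom}_{\mathbf F_p}(\mathcal F,\mathbf F_p)$. We use this to pass from $\mathbf F_p$ to $k$.

### 2.2. Scholze's functor in families

We use the theory of vector bundles on the Fargues–Fontaine curve of $F$ from [FS21, Chapters II–III]. Let $X=\mathrm{Div}^1$, so that $\mathrm{Spd}\,C\to X$ is a $W$-torsor. We write $\mathcal E\subset_x\mathcal E'$ when $\mathcal E'/\mathcal E$ is a line bundle on the divisor $x$. A fibrewise trivial bundle $\mathcal E$ of rank two defines a $G$-torsor, and hence a sheaf $\mathcal F_\pi(\mathcal E)$ for each $A$-representation $\pi$.

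Let $\mathcal P$ classify modifications $\mathcal E_0\subset_x\mathcal E_1$ with $\mathcal E_1$ fibrewise isomorphic to $\mathcal O(1/2)$. Then $\mathcal E_0$ is fibrewise trivial, and
$$g:\mathcal P\to X\times BD^\times$$
is a projective line bundle. Over $\mathrm{Spd}\,C$ we have $\mathcal P=[\mathbf P^1_C/D^\times]=[\Omega/G]$, where $\Omega$ is Drinfeld's half plane. By the Scholze–Weinstein description of the Lubin–Tate tower [SW13], this is the stack used in [HM22], and its descent to $X$ gives the Weil group action. Put $\mathcal J_X(\pi)=g_*\mathcal F_\pi(\mathcal E_0)$, with pushforward in the v-topology.

Two rank one local systems on $X$ will appear. The first is $\mathbb T=A(1)$, with monodromy $\varepsilon$. For the second, consider the $F$-line of sections of $\mathcal O(1)(-x)$ over $\mathrm{Spd}\,C$. The group $W$ acts on it through a character $W\to F^\times$, which we take as the reciprocity map. A character $\zeta$ of $F^\times$ then gives a local system $\mathbb L$ with monodromy $\zeta$. If $\pi$ has central character $\zeta$, then
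$$\mathcal F_\pi(\mathcal E\otimes\mathcal O(1)(-x))=\mathcal F_\pi(\mathcal E)\otimes\mathbb L_x.\tag{2.1}$$
A subscript $x$ denotes pullback along $x$. We likewise write $\mathcal J_x(\pi)$ for the pullback of $\mathcal J_X(\pi)$.

**Lemma 2.1.** *Let $\pi$ be an admissible $A$-representation. The pullback of $\mathcal J_X(\pi)$ to $\mathrm{Spd}\,C\times BD^\times$ is the complex associated with $\mathcal J(\pi)$. For every small v-stack $U$ over $\mathrm{Spd}\,C\times BD^\times$ and every complex $\tau$ on $U$, the trace $g_*A(1)[2]\to A$ induces an isomorphism*
$$R\mathrm{Hom}_{\mathcal P_U}(\mathcal F_\pi,g^*\tau(1)[2])\cong R\mathrm{Hom}_U(\mathcal J(\pi),\tau).$$

*Proof.* We may work modulo $\varpi$, and then over $\mathbf F_p$. By (M1), (M4) and proper base change,
$$R\Gamma(\mathcal P_U,\mathcal F_\pi)=R\mathrm{Hom}(\mathbf 1,\mathcal J(\pi)^+)=R\Gamma(U,\mathcal J(\pi)).$$
This is the first claim. By (M1) and (M2), the left side of the second claim is
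$$R\mathrm{Hom}(\mathcal F_\pi^+,g^!\tau^+)=R\mathrm{Hom}(g_*\mathcal F_\pi^+,\tau^+).$$
Now apply (M4) and (M1) again. ∎

**Lemma 2.2.** *Let $\pi$ be an admissible $A$-representation and $\pi_n=\pi/\varpi^n$. As $A$-modules, $\mathcal J^0(\pi_n)\cong\pi_n^{\mathrm{SL}_2(F)}$ and $\mathcal J^2(\pi_n)\cong(\pi_n)_{\mathrm{SL}_2(F)}$. Both are finite if $\pi$ has a central character.*

*Proof.* The group $\mathrm{SL}_2(F)$ preserves each connected component of the infinite level Lubin–Tate space [Str08]. So every section of $\mathcal F_{\pi_n}$ over $\mathbf P^1_C$ takes values in the $\mathrm{SL}_2(F)$-invariants. Likewise, for a smooth $D^\times$-representation $\tau$ killed by $\varpi^n$, every map $\mathcal F_{\pi_n}\to g^*\tau(1)$ factors through the coinvariants. By Lemma 2.1, these maps form $\mathrm{Hom}(\mathcal J^2(\pi_n),\tau)$.

We may therefore replace $\pi_n$ by its invariants or coinvariants. The sheaf is then constant on $\mathbf P^1_C$, because $\det\mathcal E_0=(\det\mathcal E_1)(-x)$, and the formulas follow. Finiteness follows from admissibility, since $F^\times\mathrm{SL}_2(F)$ is open in $G$. ∎

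### 2.3. Two modifications and a flop

Let $S$ be a small v-stack with two points $x,y\in X(S)$. Let $Z\to S$ classify injections $\alpha:\mathcal E_0\to\mathcal E_2$ of rank two bundles such that $\mathcal E_0$ and $\mathcal E_2\otimes\mathcal O(-1)$ are fibrewise trivial and $\det\alpha$ has divisor $x+y$. Let $m:Y\to Z$ and $m':Y'\to Z$ classify, respectively, the chains
$$\mathcal E_0\subset_x\mathcal E_1\subset_y\mathcal E_2\qquad\text{and}\qquad\mathcal E_0\subset_y\mathcal E_1'\subset_x\mathcal E_2.$$

The restriction $\alpha|_x$ is locally a $2\times2$ matrix of determinant zero. The stack $Y$ classifies lines in its kernel, and $Y'$ classifies lines containing its image. Let $\iota:V\to Z$ be the closed locus where $\alpha|_x=0$. On $V$ we have $x=y$ and $\mathcal E_2=\mathcal E_0(x)$. Both $m$ and $m'$ are projective line bundles over $V$, and isomorphisms over its complement $j:Z\smallsetminus V\to Z$.

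It follows that there is an exact triangle
$$A\to m_*A\xrightarrow{\ \deg\ }\iota_*A(-1)[-2],\tag{2.2}$$
with the Tate twist taken for $x$, and that $m_*m^*\mathcal F=\mathcal F\otimes m_*A$ for every complex $\mathcal F$. To check these statements, reduce to $k$, pull back to a strictly totally disconnected space, and take étale stalks. They then concern the cohomology of a point or of a projective line. The same holds for $m'$.

The next lemma is an explicit form of the commutativity constraint of geometric Satake for two minuscule modifications.

**Lemma 2.3.** *There is an isomorphism $s:m_*A\cong m'_*A$, compatible with base change in $S$. If $x=y$, so that $Y=Y'$, then*
$$s=1+\mathrm{cl}\circ\deg,\qquad \deg\circ\,\mathrm{cl}=-2,$$
*where $\mathrm{cl}:\iota_*A(-1)[-2]\to m_*A$ is the class of the divisor $m^{-1}(V)$.*

*Proof.* Consider the line bundles $\mathcal L=\mathcal E_1/\mathcal E_0$ on $Y$ and $\mathcal L'=\mathcal E_2(-y)/\mathcal E_1'(-y)$ on $Y'$. Both live on the untilt $x$. On the fibres over $V$, their degrees are $-1$ and $1$ respectively.

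The inclusion $\mathcal E_2(-y)\subset\mathcal E_1$ induces a map $\mathcal L'\to\mathcal L$ on $Y\times_ZY'$. It is an isomorphism away from $V$: there $\alpha$ is locally $\mathrm{diag}(1,\xi_x\xi_y)$, for equations $\xi_x,\xi_y$ of the divisors, and both bundles are generated by $\xi_ye_2$.

The Kummer sequence gives a first Chern class and a canonically commutative square
$$\begin{array}{ccc}
j_!A(-1)[-2]&\xrightarrow{\ c_1(j^*\mathcal L)\ }&A\\
\downarrow&&\downarrow\\
A(-1)[-2]&\xrightarrow{\ c_1(\mathcal L)\ }&m_*A.
\end{array}$$
By (2.2), the induced map on the vertical cofibres is multiplication by $\deg\mathcal L=-1$. So the square is a pushout. There is a similar pushout for $(m',\mathcal L')$. The isomorphism $j^*\mathcal L'\cong j^*\mathcal L$ identifies the two upper arrows, and this defines $s$.

Now let $x=y$. The map $\mathcal L'\to\mathcal L$ is a section of $\mathcal L\otimes\mathcal L'^{-1}$ on $Y$ with zero locus $m^{-1}(V)$. We define $\mathrm{cl}$ as its Chern class with supports. Its degree is $-1-1=-2$.

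On the pushout, $s-1$ vanishes on $A$. On $A(-1)[-2]$ it is $c_1(\mathcal L')-c_1(\mathcal L)$, trivialized away from $V$ by that section. It is therefore the composite of the projection to $\iota_*A(-1)[-2]$, which is $-\deg$, with $-\mathrm{cl}$. ∎

## 3. Representation-theoretic preparations

Put $K_j=1+p^jM_2(\mathcal O_F)$. We use the hypothesis $\dim_G\pi\le d$ in the form
$$\dim_k\pi^{K_j}=O(p^{jd}),\tag{3.1}$$
for which see [EP20, Proposition 2.18].

### 3.1. Maps from induced representations

Let $\pi$ be a smooth representation of $G$ on a torsion $\mathfrak o$-module. Define $I(\pi)$ to consist of those elements of $\mathrm{Hom}_{\mathfrak o}(\mathcal C^\infty(\Sigma,\mathfrak o),\pi)$ which are fixed by an open subgroup and killed by a power of $\varpi$. The functor $I$ is left exact.

The smooth representation $I(\pi)$ is a $G$-equivariant $\mathcal C^\infty(\Sigma,\mathfrak o)$-module. Hence [BZ76, §2.23]
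$$I(\pi)=\mathrm{Ind}_B^GR(\pi),$$
where the smooth $B$-representation $R(\pi)$ is its stalk at the base point. Evaluation at the function $1$ gives a $G$-map $\mathrm{ev}:I(\pi)\to\pi$. By construction, *the kernel of $\mathrm{ev}$ contains no nonzero $\mathcal C^\infty(\Sigma,\mathfrak o)$-submodule.*

We need an elementary case of a rigidity phenomenon familiar from the theory of Iwasawa algebras, cf. [Ard12].

**Lemma 3.1.** *Let $\mathbb K$ be the fraction field of $k[[\mathbf Z_p^d]]$. Its invariants under the scaling action of any open subgroup of $\mathbf Z_p^\times$ are $k$.*

*Proof.* Write $k[[\mathbf Z_p^d]]=k[[X_1,\dots,X_d]]$. The element $1+p^j$ sends $X_i$ to $X_i+(1+X_i)X_i^{p^j}$. If $a/b$ is invariant, Taylor expansion gives
$$\sum_iX_i^{p^j}c_i\in(X_1,\dots,X_d)^{2p^j}\quad(j\gg0),\qquad c_i=(1+X_i)(b\,\partial_ia-a\,\partial_ib).$$
For large $j$, the lowest degree terms of the nonzero summands have no monomials in common. So all $c_i$ vanish, and $a/b$ is a $p$-th power. Its $p$-th root is again invariant. Thus $a/b\in\bigcap_n\mathbb K^{p^n}=k$. ∎

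**Lemma 3.2.** *If $\pi$ is an admissible $k$-representation with $\dim_G\pi\le d$, then $R(\pi)$ is finite-dimensional.*

*Proof.* Let $R_0\subset R(\pi)$ have finite dimension $e$, and let $N_0^-\cong\mathcal O_F$ be the integral lower unipotent group. Consider the subspace
$$U=\mathcal C^\infty(N_0^-,R_0)\subset I(\pi)$$
of functions supported on $BN_0^-$, and put $U_0=U\cap\ker(\mathrm{ev})$. Both are stable under $N_0^-$, and under the matrices $\mathrm{diag}(1,u)$ for $u$ in an open subgroup of $\mathbf Z_p^\times$ small enough to fix $R_0$.

The annihilator $U_0^\perp\subset k[[N_0^-]]\otimes R_0^*$ spans a subspace of $\mathbb K^e$ stable under these $u$. Its reduced row echelon basis is invariant, so by Lemma 3.1 the subspace is $\mathbb K\otimes R_1^\perp$ for some $R_1\subset R_0$. Then $U_0$ contains $\mathcal C^\infty(N_0^-,R_1)$, which is a $\mathcal C^\infty(\Sigma,\mathfrak o)$-submodule. Hence $R_1=0$, and the dual of $U_0$ is a torsion $k[[N_0^-]]$-module.

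Put $N_j^-=N_0^-\cap K_j$. By the Hilbert–Samuel bound, $\dim U_0^{N_j^-}=O(p^{j(d-1)})$. For large $j$, the space $U^{N_j^-}$ is fixed by $K_j$, by the Iwahori decomposition. Therefore
$$\dim\pi^{K_j}\ge e\,p^{jd}-O(p^{j(d-1)}).$$
By (3.1), this bounds $e$ independently of $R_0$. ∎

### 3.2. Jacquet modules and clean representations

The following argument is of a standard kind in the mod $p$ theory of parabolic induction.

**Lemma 3.3.** *If $\pi$ is an admissible $k$-representation with a central character and $\dim_G\pi\le d$, then $\pi_N$ is finite-dimensional.*

*Proof.* Put $\sigma=\pi_N$ and let $U$ be the image of $\pi$ in $\mathrm{Ind}_B^G\sigma$. It surjects onto $\sigma$ by evaluation. Identify the functions supported on the big cell with $\mathcal C_c^\infty(N,\sigma)$. Let $\sigma'\subset\sigma$ be the largest subspace with $\mathcal C_c^\infty(N,\sigma')\subset U$. It is $T$-stable, and it is finite-dimensional by (3.1) applied to $U$.

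Let $U'$ be the image of $U$ in $\mathrm{Ind}_B^G(\sigma/\sigma')$. We claim that $U'\cap\mathcal C_c^\infty(N,\sigma/\sigma')=0$.

Otherwise, taking invariants under a large compact open subgroup $N_1\subset N$, we find a nonzero function $1_{N_1}\otimes v$ in $U'$. Let $T_1\subset T$ be an open subgroup fixing $v$. The space
$$\sigma_1=\{v'\in(\sigma/\sigma')^{T_1}:1_{N_1}\otimes v'\in U'\}$$
is finite-dimensional by admissibility. Applying $\mathrm{diag}(p,1)$ to these functions and summing over $N_1/pN_1$ shows that $\mathrm{diag}(1,p)$ preserves $\sigma_1$, and so acts bijectively on it. Hence $1_{p^jN_1}\otimes\sigma_1\subset U'$ for all $j\ge0$, and $\mathcal C_c^\infty(N,\sigma_1)\subset U'$.

If $\sigma''\subset\sigma$ is the preimage of $\sigma_1$, this says that $\mathcal C_c^\infty(N,\sigma'')\subset U+\mathrm{Ind}_B^G\sigma'$. The operators $n-1$, for $n\in N$, map the right side into $U$. Their images span the left side, because $N$ has no $k$-valued Haar measure. This contradicts the maximality of $\sigma'$ and proves the claim.

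Since $(n-1)U'$ consists of functions supported on the big cell, $N$ acts trivially on $U'$. So does its normal closure $\mathrm{SL}_2(F)$. Thus $U'$ is finite-dimensional, and so is $\sigma/\sigma'$. ∎

For an $A$-representation $\pi$, put $\pi_\infty=\pi$ if $A=k$, and $\pi_\infty=\pi\otimes L/\mathfrak o$ if $A=\mathfrak o$.

**Definition 3.4.** An admissible $A$-representation $\pi$ of $G$ is *clean* if it has a central character, has no nonzero $\mathrm{SL}_2(F)$-invariants, and satisfies the following two conditions.

- **(I)** $I(\pi_\infty)$ is killed by a nonzero element of $A$.
- **(N)** There is a $B$-stable submodule $\sigma$ with $a\pi\subset\sigma\subset\pi$ for some nonzero $a\in A$, such that $(\overline\sigma)_N=0$.

**Proposition 3.5.** *The representations of Theorem 1.1, and the unit balls of those of Theorem 1.2, are clean.*

*Proof.* Their endomorphisms are scalars (for Banach representations see [DS13]), so they have central characters. They are irreducible and are not characters, so they have no $\mathrm{SL}_2(F)$-invariants. Note also that the divisible group $N$ acts trivially on every finite module.

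Let $\pi$ be supersingular. By Lemmas 3.2 and 3.3, $R(\pi)$ and $\pi_N$ are finite-dimensional representations of $T$. If either were nonzero, $\pi\otimes\overline k$ would be a quotient or a subrepresentation of a principal series. So both vanish.

Now let $\pi$ be the unit ball of $\Pi$. The module $R(\pi_\infty)[\varpi]=R(\overline\pi)$ is finite. If $R(\pi_\infty)$ were infinite, its Tate module would be a nonzero finite free $\mathfrak o$-module with a continuous action of $T$. The map $\mathrm{ev}$ would give a nonzero map from its continuous parabolic induction to $\pi$, and $\Pi$ would be ordinary. This proves (I).

Let $\sigma$ be the closed span of the $(n-1)\pi$, for $n\in N$. By Lemma 3.3, $\pi/\sigma$ is finitely generated over $\mathfrak o$. It is finite, since otherwise Frobenius reciprocity makes $\Pi$ ordinary. The map $n\mapsto n-1$ is a homomorphism
$$N\to\mathrm{Hom}(\pi/\sigma,(\overline\sigma)_N).$$
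Its source is divisible and its target is killed by $p$, so it vanishes. Hence $(\overline\sigma)_N=0$. ∎

For clean $\pi$, Lemma 2.2 shows that $\mathcal J^0(\pi/\varpi^n)$ and $\mathcal J^2(\pi/\varpi^n)$ vanish if $A=k$, and are finite of bounded order if $A=\mathfrak o$. So the complex $\mathcal J(\pi)$ is isogenous to $\mathcal J^1(\pi)[-1]$. For clean $\pi,\pi'$ this gives
$$\mathrm{Hom}_{\mathrm{Spd}\,C\times BD^\times}(\mathcal J(\pi),\mathcal J(\pi'))\otimes A'=\mathrm{Hom}_{D^\times}(\mathcal J^1(\pi),\mathcal J^1(\pi'))\otimes A'.\tag{3.2}$$

### 3.3. Complete modules

Let $K\subset G$ be a torsion-free open pro-$p$ subgroup, and put $\Lambda=A[[K]]$, with maximal ideal $\mathfrak m$. Choose topological generators $g_1,\dots,g_r$ of $K$. Set $x_0=\varpi$ and $x_i=g_i-1$, so that $\mathfrak m=\sum x_i\Lambda$.

Call an $A[K]$-module $Q$ *complete* if the map
$$\prod_wQ\to\prod_wQ,\qquad(q_w)_w\mapsto\Big(q_w-\sum_ix_iq_{wi}\Big)_w\tag{3.3}$$
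is bijective, where $w$ runs through the finite words in $0,\dots,r$. This is a concrete version of the notion of a contramodule, and part 3 below is the contramodule Nakayama lemma; see [Pos21].

**Lemma 3.6.**

1. *Complete modules are closed under kernels, cokernels, extensions and products, and hence under sequential $\varprojlim$ and $\varprojlim^1$.*
2. *$\Lambda$-modules which are finitely generated, or killed by a power of $\mathfrak m$, are complete.*
3. *If $Q$ is complete and $Q'\subset Q$ is a submodule with $Q'=\sum x_iQ'$, then $Q'=0$.*

*Proof.* Part 1 holds because (3.3) is an endomorphism of an exact functor that preserves products. If a power of $\mathfrak m$ kills $Q$, then (3.3) is unipotent. Finitely generated modules are limits of such modules, which gives part 2.

For part 3, start from any $q_\emptyset\in Q'$ and choose recursively $q_{wi}\in Q'$ with $q_w=\sum_ix_iq_{wi}$. This family is in the kernel of (3.3), so $q_\emptyset=0$. ∎

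Geometry produces complete modules in the following way.

**Lemma 3.7.** *Let $S$ be strictly totally disconnected. Let $h:U\to S$ be a $K$-equivariant composite of open immersions and projective line bundles as in §2.1, with $K$ acting trivially on $S$. For every $K$-equivariant complex $\mathcal F$ on $U$, the modules $\mathrm{Ext}^b_U(\mathcal F,A)$ are complete.*

*Proof.* By Lemma 3.6(1), we may take $A=k$, and then work over $\mathbf F_p$. Tate twists are trivial on $S$. So (M1) and (M2) give, up to a shift,
$$R\mathrm{Hom}_U(\mathcal F,\mathbf F_p)=R\mathrm{Hom}_{\mathcal D^\varphi(S)}(h_!\mathcal F^+,\mathbf 1).$$
The object $h_!\mathcal F^+$ descends to $S\times BK$. By (M3), the right side is a sequential limit of complexes on whose cohomology $K$ acts through finite $p$-groups. These cohomology groups are killed by powers of $\mathfrak m$. Now use the Milnor sequence and Lemma 3.6. ∎

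An action of $\mathcal C^\infty(\Sigma,A)$ on a $\Lambda$-module is *compatible* if it is $K$-equivariant, and functions fixed by an open subgroup $K'\subset K$ commute with $A[[K']]$.

**Proposition 3.8.** *Let $\pi$ be an admissible $A$-representation satisfying (I), and let $M=\mathrm{Hom}_A(\pi,A)$. Let $Q$ be a complete $A$-flat $\Lambda$-module with a compatible action of $\mathcal C^\infty(\Sigma,A)$. Then $\mathrm{Hom}_\Lambda(M,Q)=0$.*

*Proof.* Give $P=\mathcal C^\infty(\Sigma,A)\otimes_AM$ the diagonal action. It is a union of finitely generated $\Lambda$-modules. Any $\Lambda$-linear $f:M\to Q$ extends to a $\Lambda$-linear map
$$\tilde f:P\to Q,\qquad e\otimes\mu\mapsto e\,f(\mu).$$

The $k$-linear dual of $P/\mathfrak mP$ embeds in $I(\overline\pi)^K$. If $A=k$, this vanishes by (I). Then $P=\mathfrak mP$, and $\tilde f=0$ by Lemma 3.6(3).

If $A=\mathfrak o$, we use in addition that $R(\overline\pi)$ is finite-dimensional. *We include this requirement in condition (I) from now on.* It holds for the representations in Proposition 3.5, by Lemma 3.2.

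Then $P/\mathfrak mP$ is finite, so $P=P_0+\mathfrak mP$ for a finitely generated submodule $P_0$. Apply Lemma 3.6(3) to the image of $P$ in the complete module $Q/\tilde f(P_0)$. It shows that $\tilde f(P)=\tilde f(P_0)$ is finitely generated over $\Lambda$.

Its Pontryagin dual is a smooth torsion $K$-representation, and it embeds in $I(\pi_\infty)$. By (I), $\tilde f(P)$ is killed by a power of $\varpi$. Since $Q$ is flat, $\tilde f=0$. ∎

## 4. The Cayley–Hamilton identity and applications

Return to the notation of §2.3. For $A$-representations $\pi,\pi'$ of $G$, put
$$\mathcal F_0=\mathcal F_\pi(\mathcal E_0),\qquad\mathcal F_2=\mathcal F_{\pi'}(\mathcal E_2\otimes\mathcal O(-1)).$$
These are sheaves on $Z$, and we use the same names for their pullbacks. Set
$$H(S)=\mathrm{Ext}^2_Y(\mathcal F_0,\mathcal F_2),\qquad H'(S)=\mathrm{Ext}^2_{Y'}(\mathcal F_0,\mathcal F_2).$$

### 4.1. Vanishing along the unstable locus

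Let $Y^\circ\subset Y$ be the open substack where $\mathcal E_1$ is fibrewise $\mathcal O(1/2)$. On its closed complement $i:\partial\to Y$, the bundle $\mathcal E_1$ is fibrewise $\mathcal O(1)\oplus\mathcal O$. Intersecting $\mathcal E_0$ with the destabilizing line gives a line subbundle of degree zero, and hence a $B$-torsor on $\partial$. So every $A$-representation $\sigma$ of $B$ gives a sheaf $\mathcal F_\sigma$ on $\partial$, and $i^*\mathcal F_0=\mathcal F_{\pi|_B}$.

**Theorem 4.1.** *Let $\pi'$ be admissible and satisfy (I). For every $S$ and every $A$-representation $\sigma$ of $B$,*
$$\mathrm{Ext}^b_Y(i_*\mathcal F_\sigma,\mathcal F_2)=0\quad\text{for }b\le2.$$
*If $(\overline\sigma)_N=0$, this also holds for $b=3$.*

*Proof.* Put $b_0=3$ if $(\overline\sigma)_N=0$, and $b_0=2$ otherwise. By v-descent we may assume that $S$ is strictly totally disconnected.

Let $\widetilde Y\to Y$ be the $G$-torsor of isomorphisms $\mathcal E_2\cong\mathcal O(1)^2$. For $K$ as in §3.3, the Čech nerve of the étale cover $[\widetilde Y/K]\to Y$ consists of disjoint unions of stacks $[\widetilde Y/K']$ of the same kind. So it suffices to prove vanishing in degrees $\le b_0$ on each $[\widetilde Y/K]$. Put
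$$Q^b=\mathrm{Ext}^b_{\widetilde Y}(i_*\mathcal F_\sigma,A).$$

*Step 1: the geometry.* The choice of $\mathcal E_1\subset_y\mathcal O(1)^2$ is a projective line over the untilt $y$. The further choice of $\mathcal E_0\subset_x\mathcal E_1$ is a projective line bundle over the untilt $x$. The space $\widetilde Y$ is open in this bundle. Thus $h:\widetilde Y\to S$ is as in Lemma 3.7, with $h^!=h^*[4]$.

The bundle $\mathcal E_1$ is unstable exactly over the rational points $\Sigma\times S$ of the first projective line. Let $\mathbb A\subset\widetilde Y$ be the fibre over the base point, where $\mathcal E_1=\mathcal O(1)\oplus\mathcal O(1)(-y)$. A continuous section $\Sigma\to G$ identifies the preimage of $\partial$ with $\Sigma\times\mathbb A$. Under this identification, $\mathcal F_\sigma$ is pulled back from $\mathbb A$.

A modification $\mathcal E_0\subset_x\mathcal E_1$ is semistable exactly when it does not contain the summand $\mathcal O(1)$. So $h_0:\mathbb A\to S$ is an affine line, and on it we have
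$$0\to\mathcal O(1)(-x)\to\mathcal E_0\to\mathcal O(1)(-y)\to0.$$
Trivialize the outer terms over $S$. A splitting is then a section $(z,1)$ of $\mathcal E_0\subset\mathcal O(1)\oplus\mathcal O$, and $z$ determines $\mathcal E_0$. Hence the $N$-torsor of splittings over $\mathbb A$ is the Banach–Colmez space of sections of $\mathcal O(1)$. This is a perfectoid open disc over $S$ [FS21, §II.2], so its geometric fibres are connected.

*Step 2: $Q^b=0$ for $b<b_0$, and $Q^{b_0}$ is $A$-flat.* It suffices to prove the vanishing for $A=k$. By Step 1,
$$h_!(i_*\mathcal F_\sigma)^+=\mathcal C^\infty(\Sigma,\mathbf F_p)\otimes h_{0!}\mathcal F_\sigma^+.$$
Apply (M1) and (M2), first for $h$ and then for $h_0$. We obtain
$$R\mathrm{Hom}_{\widetilde Y}(i_*\mathcal F_\sigma,k)\cong\prod R\mathrm{Hom}_{\mathbb A}(\mathcal F_\sigma,k)[-2],$$
with the product indexed by a basis of $\mathcal C^\infty(\Sigma,\mathbf F_p)$. This lies in degrees $\ge2$.

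A map $\mathcal F_\sigma\to k$ on $\mathbb A$ pulls back to an $N$-equivariant map of constant sheaves $\sigma\to k$ on the disc. On each geometric fibre it is constant by connectedness, so it is an $N$-invariant linear form on $\sigma$. It therefore vanishes when $\sigma_N=0$.

*Step 3: one more degree.* Let $u:\widetilde Y\to[\widetilde Y/K]$ be the projection. The complex $u_*A$ is the sheaf attached to $\mathcal C(K,A)$, so
$$Q^b=\mathrm{Ext}^b_{[\widetilde Y/K]}(i_*\mathcal F_\sigma,u_*A)$$
is a $\Lambda$-module. It is complete by Lemma 3.7.

Locally constant functions on $\Sigma$ act on $i_*\mathcal F_\sigma$ over $\widetilde Y$. Those fixed by $K'$ already act over $[\widetilde Y/K']$. So they give a compatible action on $Q^b$.

Let $M'=\mathrm{Hom}_A(\pi',A)$. A finite free $\Lambda$-resolution of $M'$ dualizes to a resolution of $\pi'$ by finite sums of copies of $\mathcal C(K,A)$. This gives a spectral sequence
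$$\mathrm{Ext}^a_\Lambda(M',Q^b)\Longrightarrow\mathrm{Ext}^{a+b}_{[\widetilde Y/K]}(i_*\mathcal F_\sigma,\mathcal F_2).$$
By Step 2, the only possible term of total degree $\le b_0$ is $\mathrm{Hom}_\Lambda(M',Q^{b_0})$. It vanishes by Proposition 3.8. ∎

**Corollary 4.2.** *Let $\pi'$ be clean. For every $A$-representation $\pi$, the restriction map*
$$H(S)\to\mathrm{Ext}^2_{Y^\circ}(\mathcal F_0,\mathcal F_2)$$
*is injective. If $\pi$ is clean, it is an isogeny.*

*Proof.* Use the excision sequence and Theorem 4.1. For $a$ and $\sigma$ as in (N), multiplication by $a$ on $i_*i^*\mathcal F_0$ factors through $i_*\mathcal F_\sigma$. So $a$ kills $\mathrm{Ext}^3_Y(i_*i^*\mathcal F_0,\mathcal F_2)$. ∎

### 4.2. The main result

Let $\pi,\pi'$ be clean, and let $\zeta$ be the central character of $\pi'$. Put
$$S_2=\mathrm{Spd}\,C\times\mathrm{Spd}\,C.$$
This is a $W\times W$-torsor over $X\times X$. We let $S_1=\mathrm{Spd}\,C$ map to it diagonally.

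The space $S_2$ is connected. Indeed, $C^\flat$ is a completed algebraic closure of $\overline{\mathbf F}_p((t))$, so $S_2$ is a cofiltered limit of punctured open discs along finite maps. The preimage of a closed annulus is a closed annulus at each level. So $S_2$ is an increasing union of connected spaces.

Fix generators of $\mathbb L$ and $\mathbb T$ over $\mathrm{Spd}\,C$, and let $S$ be $S_1$ or $S_2$. The two modifications $\mathcal E_0\subset_x\mathcal E_1$ and $\mathcal E_2(-y)\subset_y\mathcal E_1$ identify
$$Y^\circ=\mathcal P_x\times_{S\times BD^\times}\mathcal P_y.$$
Apply Lemma 2.1 with $U=\mathcal P_y$, followed by adjunction and (2.1). We obtain
$$\mathrm{Ext}^2_{Y^\circ}(\mathcal F_0,\mathcal F_2)\cong\mathrm{Hom}_{S\times BD^\times}\big(\mathcal J_x(\pi),\ \mathcal J_y(\pi')\otimes\mathbb L_y^{-1}\otimes\mathbb T_x^{-1}\big).\tag{4.1}$$

By Lemma 2.1, both complexes on the right are pulled back from $BD^\times$. Modulo each $\varpi^n$, a morphism between them induces a map of constant sheaves on $S$ in degree one. This map is constant, because $S$ is connected. So restriction to $Y^\circ$ defines
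$$\theta:H(S)\to\mathcal H:=\mathrm{Hom}_{D^\times}(\mathcal J^1(\pi),\mathcal J^1(\pi')),$$
compatibly with restriction from $S_2$ to $S_1$. Exchanging $x$ and $y$ defines $\theta':H'(S)\to\mathcal H$. Over $S_1$ we have $H=H'$ and $\theta=\theta'$.

From now on, we tensor these groups with $A'$. By Corollary 4.2, (4.1) and (3.2), *$\theta$ is surjective over $S_2$ and bijective over $S_1$.*

The isomorphism (4.1) is natural, so it is $W\times W$-equivariant over $S_2$. For $\gamma\in W$ this gives
$$\theta((1,\gamma)c)=\zeta(\gamma)^{-1}\gamma\,\theta(c),\qquad\theta'((1,\gamma)c')=\varepsilon(\gamma)^{-1}\theta'(c')\,\gamma^{-1}.\tag{4.2}$$

Next, we have $H(S)=\mathrm{Ext}^2_Z(\mathcal F_0,\mathcal F_2\otimes m_*A)$. So Lemma 2.3 gives an isomorphism $s:H(S)\to H'(S)$. It is $W\times W$-equivariant over $S_2$, since it is defined over $X\times X$. Over $S_1$ we have $V=\mathrm{Spd}\,C\times BG$, and that lemma also gives maps
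$$\deg:H(S_1)\to\mathrm{Hom}_G(\pi,\pi'),\qquad\mathrm{cl}:\mathrm{Hom}_G(\pi,\pi')\to H(S_1).$$
These play the roles of annihilation and creation operators.

**Lemma 4.3.** *For $u\in\mathrm{Hom}_G(\pi,\pi')$, we have $\theta(\mathrm{cl}(u))=\mathcal J^1(u)$.*

*Proof.* Let $p_1,p_2:Y^\circ\to\mathcal P$ be the projections. The morphism attached to a class $c$ by (4.1) is adjoint to
$$g^*\mathcal J(\pi)=p_{2*}p_1^*\mathcal F_\pi\xrightarrow{\ c\ }p_{2*}p_2^*\mathcal F_{\pi'}[2]\xrightarrow{\ \mathrm{tr}\ }\mathcal F_{\pi'}.$$
On $Y^\circ$, the map $\mathcal L'\to\mathcal L$ is the standard equation of the diagonal $\Delta$. So $\mathrm{cl}(u)$ is the composite
$$p_1^*\mathcal F_\pi\to\Delta_*\mathcal F_\pi\xrightarrow{\ u\ }\Delta_*\mathcal F_{\pi'}\to p_2^*\mathcal F_{\pi'}[2],$$
where the last map is the class of $\Delta$. This class has degree one on the fibres of $p_2$. The first display therefore becomes the counit $g^*\mathcal J(\pi)\to\mathcal F_\pi$ followed by $u$, which is adjoint to $\mathcal J(u)$. ∎

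For $c\in H(S_2)$, write $\deg c$ for $\deg(c|_{S_1})$. Both $\theta$ and $\theta'$ can be computed over $S_1$. So Lemmas 2.3 and 4.3 give
$$\theta'(sc)=\theta(c)+\mathcal J^1(\deg c).$$
Apply this to both $c$ and $(1,\gamma)c$, and use (4.2). With $f=\theta(c)$, we obtain
$$\varepsilon(\gamma)^{-1}\big(f+\mathcal J^1(\deg c)\big)\gamma^{-1}=\zeta(\gamma)^{-1}\gamma f+\mathcal J^1\big(\deg((1,\gamma)c)\big).\tag{4.3}$$

The following theorem needs no irreducibility.

**Theorem 4.4.** *Let $\pi$ be clean, with central character $\zeta$.*

1. *For each $\gamma\in W$ there is $t_\pi(\gamma)\in\mathrm{End}_G(\pi)\otimes A'$ such that*
$$\gamma+(\zeta\varepsilon^{-1})(\gamma)\,\gamma^{-1}=\mathcal J^1(t_\pi(\gamma))\quad\text{on }\mathcal J^1(\pi)\otimes A'.$$
2. *If $2\ne0$ in $A$, then $\mathcal J^1$ is injective on $\mathrm{Hom}_G(\pi,\pi')\otimes A'$ for every clean $\pi'$. In this case $t_\pi(\gamma)$ is unique, and is natural in $\pi$.*

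*Proof.* Take $\pi'=\pi$ and choose $c\in H(S_2)$ with $\theta(c)=1$. Since $\theta$ is injective over $S_1$, Lemma 4.3 gives $c|_{S_1}=\mathrm{cl}(1)$. Hence $\deg c=-2$, and (4.3) reads
$$-\varepsilon(\gamma)^{-1}\gamma^{-1}=\zeta(\gamma)^{-1}\gamma+\mathcal J^1\big(\deg((1,\gamma)c)\big).$$
This proves part 1, with $t_\pi(\gamma)=-\zeta(\gamma)\deg((1,\gamma)c)$.

If $\mathcal J^1(u)=0$, the same injectivity gives $\mathrm{cl}(u)=0$, so $-2u=\deg\mathrm{cl}(u)=0$. Naturality follows, because every $\mathcal J^1(u)$ commutes with $W$. ∎

*Proof of Theorems 1.1 and 1.2.* By Proposition 3.5, Theorem 4.4 applies to $\pi$, or to the unit ball of $\Pi$. Part 2 shows that $\mathcal J^1\otimes A'\ne0$. Put $\delta=\zeta\varepsilon^{-1}$. Since $G$-endomorphisms are scalars, part 1 shows that
$$t(\gamma):=\gamma+\delta(\gamma)\gamma^{-1}$$
is a scalar for $\gamma\in W$. By continuity it is a scalar for all $\gamma\in\mathrm{Gal}_F$, and $t$ is a continuous function.

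Clearly $t(1)=2$, and $t$ is invariant under conjugation. Expanding $t(\gamma)t(\gamma')=\gamma\,t(\gamma')+\delta(\gamma)\,t(\gamma')\,\gamma^{-1}$ gives
$$t(\gamma)t(\gamma')=t(\gamma\gamma')+\delta(\gamma')\,t(\gamma\gamma'^{-1}).$$
Thus $(t,\delta)$ is a continuous two-dimensional determinant. By [Che14], it is the trace and determinant of a unique continuous semisimple representation over the algebraic closure. This representation satisfies (1.1). Conversely, since $\mathcal J^1\otimes A'\neq0$, the identity (1.1) and the determinant determine the trace. ∎

### 4.3. Applications to the Jacquet–Langlands correspondence

*Proof of Theorem 1.3.* Let $\mathcal H_0\subset\mathcal H$ be spanned by the maps $\gamma\,\mathcal J^1(u)$, for $\gamma\in W$ and $u\in\mathrm{Hom}_G(\pi,\pi')$. It is stable under composition with $W$ on either side. Since $\theta$ is surjective, (4.3) gives
$$\gamma f\equiv(\zeta\varepsilon^{-1})(\gamma)\,f\gamma^{-1}\pmod{\mathcal H_0}\qquad\text{for all }f\in\mathcal H.$$

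Left and right composition commute. So the operators of left composition by $W$ commute with one another on $\mathcal H/\mathcal H_0$. But the left action factors through $\mathrm{End}(\rho(\pi'))$, which is simple and noncommutative. Hence $\mathcal H=\mathcal H_0$.

If $\pi\not\cong\pi'$, this space is zero. If $\pi=\pi'$, it is $\mathrm{End}(\rho(\pi'))$, so $\mathrm{JL}(\pi')$ has only scalar endomorphisms. ∎

### 4.4. Subquotients and extensions

The functor $\mathcal J^1$ is exact only up to finite-dimensional terms. To follow parameters through subquotients, we need to strengthen the nonvanishing statement.

**Lemma 4.5.** *For $\pi$ as in Theorem 1.1, $\mathcal J^1(\pi)$ is infinite-dimensional.*

*Proof.* Suppose that $\tau=\mathcal J^1(\pi)$ is finite-dimensional, and work over $S_1$. We have $\mathcal J(\pi)=\tau[-1]$. Under Lemma 2.1, its identity corresponds to a class
$$\beta\in\mathrm{Ext}^1_{[\Omega/G]}(\mathcal F_\pi,g^*\tau).$$
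By Lemma 4.3 and the naturality of Lemma 2.1, the class $\mathrm{cl}(1)|_{Y^\circ}$ factors through $p_1^*\beta$.

The class $\beta$ induces an equivariant map $\pi\to H^1(\Omega,g^*\tau)$. Since $\tau$ is finite-dimensional, the target is complete by Lemma 3.7. On the other hand, $\pi$ has no finite-dimensional quotient, so its $K$-coinvariants vanish [HM22, Proposition 3.8]. By Lemma 3.6(3), the map is zero.

Choose a nonzero $v\in\pi^K$. The class $\beta(v)\in H^1([\Omega/K],g^*\tau)$ then comes from $H^1(K,H^0(\Omega,g^*\tau))$. So it vanishes after shrinking $K$.

Let $u:\text{c-Ind}_K^Gk\to\pi$ correspond to $v$. We have shown that $\beta\circ u=0$, so $\mathrm{cl}(u)$ vanishes on $Y^\circ$. The maps $\mathrm{cl}$ and $\deg$, and the injectivity in Corollary 4.2, are available for any smooth source. Thus $\mathrm{cl}(u)=0$ and $2u=0$, a contradiction. ∎

**Proposition 4.6.** *Let $p$ be odd, and let $\pi_1$ be an admissible $k$-representation with central character $\zeta$. Let $r$ be a two-dimensional mod $p$ representation of $\mathrm{Gal}_F$ with determinant $\zeta\varepsilon^{-1}$. Suppose that each operator*
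$$\gamma^2-\operatorname{tr}r(\gamma)\,\gamma+\det r(\gamma)$$
*has finite rank on $\mathcal J^1(\pi_1)$. Then $\rho(\pi)\cong r^{\mathrm{ss}}$ for every subquotient $\pi$ of $\pi_1$ as in Theorem 1.1.*

*Proof.* By Lemma 2.2 and the long exact sequences, the operator has finite rank on $\mathcal J^1(\pi)$. There it equals $(\operatorname{tr}\rho(\pi)(\gamma)-\operatorname{tr}r(\gamma))\,\gamma$. By Lemma 4.5, the two traces agree. ∎

Scholze's local-global compatibility theorem [Sch18, §§5–7] supplies the hypothesis of this proposition for non-Eisenstein Hecke eigenspaces on definite quaternion algebras. There $r$ is the restriction of the global Galois representation, suitably normalized. So the local parameters constructed here agree with the global ones.

*Proof of Theorem 1.4.* For part 1, let $\Theta$ be the unit ball of $\Pi$. By Lemma 2.2 and cleanness, $\mathcal J^1(\Theta)$ has finite torsion, and $\mathcal J^1(\Theta)\to\mathcal J^1(\overline\Theta)$ has finite cokernel. So (1.1) for $\Pi$ gives the hypothesis of Proposition 4.6 for $\pi_1=\overline\Theta$ and $r=\overline{\rho(\Pi)}$.

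For part 2, let $\pi''$ be an extension with a central character. It is clean, because $I$ and invariants are left exact and $N$-coinvariants are right exact. The two parameters have the same determinant, so their traces differ at some $\gamma\in W$. By Theorem 4.4(2), the endomorphism $t_{\pi''}(\gamma)$ acts on $\pi'$ and on $\pi$ by distinct scalars. Its eigenspaces split the extension. ∎

## References

- [Ard12] K. Ardakov, *Prime ideals in nilpotent Iwasawa algebras*, Invent. Math. 190 (2012).
- [BHHMS23] C. Breuil, F. Herzig, Y. Hu, S. Morra, B. Schraen, *Gelfand–Kirillov dimension and mod $p$ cohomology for $\mathrm{GL}_2$*, Invent. Math. 234 (2023).
- [BHHMS25] C. Breuil, F. Herzig, Y. Hu, S. Morra, B. Schraen, *Conjectures and results on modular representations of $\mathrm{GL}_n(K)$ for a $p$-adic field $K$*, Mem. Amer. Math. Soc. (2025).
- [BLR91] N. Boston, H. Lenstra, K. Ribet, *Quotients of group rings arising from two-dimensional representations*, C. R. Acad. Sci. Paris 312 (1991).
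- [BP12] C. Breuil, V. Paškūnas, *Towards a modulo $p$ Langlands correspondence for $\mathrm{GL}_2$*, Mem. Amer. Math. Soc. 216 (2012).
- [BZ76] J. Bernstein, A. Zelevinsky, *Representations of the group $\mathrm{GL}(n,F)$ where $F$ is a non-archimedean local field*, Russian Math. Surveys 31 (1976).
- [CDP14] P. Colmez, G. Dospinescu, V. Paškūnas, *The $p$-adic local Langlands correspondence for $\mathrm{GL}_2(\mathbf Q_p)$*, Camb. J. Math. 2 (2014).
- [Che14] G. Chenevier, *The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings*, in Automorphic forms and Galois representations, vol. 1 (2014).
- [Col10] P. Colmez, *Représentations de $\mathrm{GL}_2(\mathbf Q_p)$ et $(\varphi,\Gamma)$-modules*, Astérisque 330 (2010).
- [DS13] G. Dospinescu, B. Schraen, *Endomorphism algebras of admissible $p$-adic representations of $p$-adic Lie groups*, Represent. Theory 17 (2013).
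- [EP20] M. Emerton, V. Paškūnas, *On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras*, J. Éc. polytech. Math. 7 (2020).
- [FS21] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.
- [HM22] D. Hansen, L. Mann, *$p$-adic sheaves on classifying stacks, and the $p$-adic Jacquet–Langlands correspondence*, arXiv preprint, July 2022.
- [HW22] Y. Hu, H. Wang, *On some mod $p$ representations of quaternion algebra over $\mathbf Q_p$*, arXiv:2201.01464.
- [Laf18] V. Lafforgue, *Chtoucas pour les groupes réductifs et paramétrisation de Langlands globale*, J. Amer. Math. Soc. 31 (2018).
- [Man22] L. Mann, *A $p$-adic 6-functor formalism in rigid-analytic geometry*, arXiv:2206.02022.
- [Paš13] V. Paškūnas, *The image of Colmez's Montreal functor*, Publ. Math. IHÉS 118 (2013).
- [Paš22] V. Paškūnas, *On some consequences of a theorem of J. Ludwig*, arXiv:1804.07567.
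- [Pos21] L. Positselski, *Contramodules*, Confluentes Math. 13 (2021).
- [Sch18] P. Scholze, *On the $p$-adic cohomology of the Lubin–Tate tower*, Ann. Sci. Éc. Norm. Supér. 51 (2018).
- [Sor26] R. Sorgdrager, *Gelfand–Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\mathrm{GL}_2$ and quaternion units*, arXiv:2602.08856.
- [Str08] M. Strauch, *Geometrically connected components of Lubin–Tate deformation spaces with level structures*, Pure Appl. Math. Q. 4 (2008).
- [SW13] P. Scholze, J. Weinstein, *Moduli of $p$-divisible groups*, Camb. J. Math. 1 (2013).
- [Tan26] C. Tang, *On the self-extensions of the mod $p$ Jacquet–Langlands correspondence over $\mathbf Q_p$*, arXiv:2611.24405.
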